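# Convex position, lattice polytopes and maximal affine surface area in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex body $K\subset\mathbb R^d$ we find the logarithmic asymptotics of the probability that $n$ random points of $K$ are in convex position, and of the number of convex lattice polytopes in a large dilate of $K$. Both are governed by the largest affine surface area of a convex subset of $K$. In both models we prove a large deviation principle for the shape. We also show that the maximizing subset is unique in $\mathbb R^3$, so every three-dimensional convex body has a limit shape. The first result allows a prescribed proportion of interior points. In the plane, this proves the two conjectures of Marckert and Morin.

## 1. Introduction

Throughout,
$$d\ge2,\qquad m=d-1,\qquad \gamma=\frac{d-1}{d+1}.$$
We write $|A|$ for Lebesgue measure and $[A]$ for the convex hull. For a convex body $K\subset\mathbb R^d$, let $\mathcal C(K)$ be the compact space of its nonempty compact convex subsets, with the Hausdorff metric. The affine surface area of a convex body is
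$$\Omega(C)=\int_{\partial C}\kappa^{1/(d+1)}\,d\mathcal H^{d-1},$$
where $\kappa$ is the generalized Gauss curvature. We put $\Omega(C)=0$ if $C$ has empty interior. For $\lambda\ge0$, with the convention $0^0=1$, let
$$\Phi_\lambda(C)=\Omega(C)^{1/\gamma}\,|C|^\lambda .$$

We study two models.

* $Q_{n,k}(K)$ is the probability that the convex hull of $n+k$ independent uniform points of $K$ has exactly $n$ vertices. Thus $Q_{n,0}(K)$ is the probability that $n$ points are in convex position.
* $\mathcal P_t(K)$ is the set of convex polytopes in $K$ with vertices in $t^{-1}\mathbb Z^d$.

### Previous results

**The plane.** For $|K|=1$, Bárány [3] proved that $n^2Q_{n,0}(K)^{1/n}\to\frac{e^2}{4}\max\Phi_0$, and that the conditioned polygon converges to the unique maximizer. The corresponding results for lattice polygons are due to Bárány, Sinai and Vershik [1, 22, 24], and to Bárány [2] for general $K$. Vershik and Zeitouni [25] obtained large deviations. Bates and Sen [9] recently treated convex chains with non-uniform densities.

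Marckert and Morin [16] allowed $\lfloor\lambda n\rfloor$ interior points and solved the problem for convex chains in a triangle. For general planar $K$ they conjectured the asymptotics of $Q_{n,\lfloor\lambda n\rfloor}(K)$ and the limit shape, assuming that $\Phi_\lambda$ has a unique maximizer. They left that uniqueness open.

**Higher dimensions.** Here the orders of magnitude are known; see the survey [5]. Bárány [4] showed that $n^{2/(d-1)}Q_{n,0}(K)^{1/n}$ stays between two positive constants. The results of Bárány–Vershik [8] and Bárány–Larman [7] give $\log\#\mathcal P_t(K)\asymp t^{d\gamma}$. Limit shapes are known for the subclass of lattice zonotopes [6]. To my knowledge, in neither model was the existence of the limit, or of a limit shape, known for any convex body of dimension $d\geq 3$.

The maximizers of $\Omega$ in $\mathcal C(K)$ are studied in [10, 20, 21]. Uniqueness is known when $K$ is of elliptic type [20], and in the related problem for graphs with prescribed boundary data [23]. I know of no uniqueness theorem for general $K$ beyond the plane.

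### New results

**Theorem 1.** There is a constant $c_d\in(0,\infty)$, with $c_2=e^2/4$, such that the following holds. If $|K|=1$ and $k_n/n\to\lambda\in[0,\infty)$, then
$$\lim_{n\to\infty}n^{2/(d-1)}\,Q_{n,k_n}(K)^{1/n}=c_d\,\frac{(1+\lambda)^{1+\lambda}}{\lambda^\lambda}\,\max_{\mathcal C(K)}\Phi_\lambda .$$
Conditioned on having $n$ vertices, the convex hull satisfies a large deviation principle in $\mathcal C(K)$ with speed $n$ and rate function $\log\max\Phi_\lambda-\log\Phi_\lambda$.

**Theorem 2.** There is a constant $b_d\in(0,\infty)$ such that, for every convex body $K$,
$$\lim_{t\to\infty}t^{-d(d-1)/(d+1)}\log\#\mathcal P_t(K)=b_d\max_{\mathcal C(K)}\Omega .$$
A uniform element of $\mathcal P_t(K)$ satisfies a large deviation principle in $\mathcal C(K)$ with speed $t^{d\gamma}$ and rate function $b_d(\max\Omega-\Omega)$.

**Theorem 3.** The maximizer of $\Phi_\lambda$ in $\mathcal C(K)$ is unique in each of the following cases:

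1. $d=3$, $\lambda=0$, and $K$ is arbitrary;
2. $d=2$, and $\lambda$ and $K$ are arbitrary;
3. $K$ is an ellipsoid, and $d$ and $\lambda$ are arbitrary. The maximizer is then $K$.

The main case is 1. Case 2 with $\lambda=0$ is Bárány's, and case 3 follows at once from the affine isoperimetric inequality.

The rate functions are lower semicontinuous on a compact space. So in every dimension the random polytope concentrates exponentially on the set of maximizers. Theorem 3 then gives the following.

**Corollary 4.** Every convex body in $\mathbb R^3$ has a limit shape, and it is the same for points in convex position and for lattice polytopes. An ellipsoid of any dimension is its own limit shape. Both conjectures of [16] hold for every planar convex body, with no uniqueness hypothesis.

I do not evaluate $b_d$ or $c_d$ for $d\ge3$. I also do not prove uniqueness for general $K$ when $d\ge4$, or when $d=3$ and $\lambda>0$. Theorems 1 and 2 do not need it.

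### Method

The planar proofs rest on exact formulas or generating functions. We use instead the self-similarity of the paraboloid. A constant is defined as an upper limit for one paraboloid cap (§3). Blowing up at points of twice differentiability gives the upper bound for all bodies (§4). Packing the cap with small copies of itself shows that the upper limit is also a lower limit (§5). For lattices, both steps use mixing on the space of lattices.

The comparison with paraboloids follows the spirit of Ludwig and Reitzner's characterization of affine surface area [14]. The multiscale packing is of the Ornstein–Weiss type [17]. Uniqueness in $\mathbb R^3$ (§8) comes from a concavity property of $\Omega$ under slice-by-slice Minkowski addition. The coordinates used there are a form of the partial Legendre transform from Monge–Ampère theory.

## 2. Tools

Points of $\mathbb R^d$ are often written $(x,y)\in\mathbb R^m\times\mathbb R$. The closed unit ball of $\mathbb R^m$ is $\mathbb B$. The letters $c,c'$ denote positive constants depending only on $d$. A *smooth body* is a convex body with $C^\infty$ boundary and positive curvature. We use the following known results.

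**(A) Affine surface area** ([12], [15], [19, §10.5]). The functional $\Omega$ is upper semicontinuous, and $\Omega(gC)=|\det g|^\gamma\Omega(C)$ for affine $g$. The ratio $\Omega(C)/|C|^\gamma$ is largest for ellipsoids. On the graph of a convex function $f$, the affine area element is $(\det D^2f)^{1/(d+1)}dx$. In terms of the support function $h_C$,
$$\Omega(C)=\int_{S^{d-1}}\det\big(D^2h_C(v)|_{v^\perp}\big)^{d/(d+1)}\,dv. \tag{1}$$

**(B) Convex functions.** A convex function $f$ has a second-order Taylor expansion almost everywhere (Alexandrov). This defines the Hessians above. If $N$ is a null set, then $\det D^2f=0$ almost everywhere on $\{\nabla f\in N\}$, by the area formula.

**(C) Vitali's theorem** [18, Ch. IV]. Let $A\subset \mathbb R^m$ be bounded and measurable. Suppose that for almost every $p\in A$, a given family contains sets $p+rE_p$ with arbitrarily small $r$, where $E_p$ is an origin-symmetric convex body. Then finitely many disjoint members cover all of $A$ except a set of arbitrarily small measure. Lebesgue's differentiation theorem also holds along such sets.

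**(D) Orders of magnitude.** For a cube, $c\le n^{2/(d-1)}Q_{n,0}^{1/n}\le c'$ [4]. Up to lattice-preserving affine maps, there are at most $\exp(cV^\gamma)$ full-dimensional lattice polytopes of volume at most $V$, for $V\geq1$ [8]. The convex hull of the integer points in a centred ball of large radius $t$ has at least $ct^{d\gamma}$ vertices [7].

**(E) The space of lattices.** Let $\mathcal L=SL_d(\mathbb R)/SL_d(\mathbb Z)$, with its invariant probability measure $\mu$. For $r>0$ and $p\in\mathbb R^m$, put
$$a_r(x,y)=(r^{1/d}x,\ r^{-m/d}y),\qquad u_p(x,y)=(x,\ y-\langle p,x\rangle).$$
The flow $a_r$ is mixing [11]. If $\Lambda\in\mathcal L$ is fixed and $p$ is uniform in a ball, then the law of $a_su_p\Lambda$ converges weakly to $\mu$ as $s\to0$ [13, Theorems 1.1–1.2].

**Lemma 5.** Every convex body $C$ is a limit of smooth bodies $C_i\subset C$ with $\Omega(C_i)\to\Omega(C)$.

*Proof.* Let $\psi$ be a smooth radial probability density supported in $\{\frac12\le|v|\le1\}$. By [19, Theorem 3.4.1],
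$$h_\varepsilon(\xi)=\int h_C(\xi+\varepsilon|\xi|v)\,\psi(v)\,dv+\varepsilon|\xi|$$
is the support function of a smooth body, and these bodies tend to $C$.

At a unit vector where $h_C$ has a second-order expansion, $D^2h_\varepsilon\to D^2h_C$. Indeed, the integral changes the Taylor polynomial only by a fixed multiple of $\varepsilon^2|\xi|^2$. The remainder is $o(\varepsilon^2)$ on the support of the kernel, and the kernel has second derivatives $O(\varepsilon^{-d-2})$.

Now (1), Fatou's lemma and upper semicontinuity give convergence of $\Omega$. Homotheties with ratios tending to $1$ put the bodies inside $C$. ∎

**Lemma 6.** Let $\Lambda\in\mathcal L$.

(a) Let $\mathcal O\subset\mathcal L$ be open and nonempty, let $\rho_j\to\infty$ and $\eta>0$, and fix a ball in $\mathbb R^m$. There is $J$ with the following property. For all small $s$, every $p$ in the ball outside a set of measure less than $\eta$ satisfies $a_{s\rho_j}u_p\Lambda\in\mathcal O$ for some $j\le J$.

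(b) For almost every $p$, every point of $\mathcal L$ is a limit point of $a_ru_p\Lambda$ as $r\to0$.

*Proof.* Let $N$ be the complement of $\bigcup_j a_{\rho_j}^{-1}\mathcal O$. By mixing,
$$0=\mu(N\cap a_{\rho_j}^{-1}\mathcal O)\to\mu(N)\mu(\mathcal O).$$
So $\mu(N)=0$, and the measure of the open set $\bigcup_{j\le J}a_{\rho_j}^{-1}\mathcal O$ tends to $1$ as $J\to\infty$. Equidistribution now gives (a).

By (a), for each $r_0>0$ the set of $p$ with $a_ru_p\Lambda\notin\mathcal O$ for all $r<r_0$ is null. Letting $\mathcal O$ run through a countable base gives (b). ∎

## 3. A common framework

A *medium* $M$ of intensity $z$ is one of two measures:

* in the *continuous case*, $z$ times Lebesgue measure;
* in the *lattice case*, counting measure on a translate of $z^{-1/d}\Lambda$, where $\Lambda\in\mathcal L$ is called the *shape* of $M$.

We treat the two cases together. **In the continuous case, every condition on shapes is understood to hold automatically.**

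For a Borel family $\mathcal E$ of finite subsets of $\mathbb R^d$, define its weight
$$W_M(\mathcal E)=\sum_{n\ge0}\frac1{n!}M^{\otimes n}\big\{(\xi_1,\dots,\xi_n)\text{ distinct}:\{\xi_1,\dots,\xi_n\}\in\mathcal E\big\}.$$
In the lattice case this counts the members of $\mathcal E$ that lie in the lattice. Weights have two basic properties.

* *Covariance.* For an affine bijection $g$, we have $W_M(g\mathcal E)=W_{g^{-1}M}(\mathcal E)$, and $g^{-1}M$ has intensity $z|\det g|$.
* *Product rule.* If families $\mathcal E_i$ live on disjoint sets, the family of unions $\bigcup X_i$ with $X_i\in\mathcal E_i$ has weight $\prod W_M(\mathcal E_i)$.

Let $M_z$ be $z$ times Lebesgue measure, or counting measure on $z^{-1/d}\mathbb Z^d$, respectively. Write $W_z=W_{M_z}$ and
$$\overline w(\mathcal E)=\limsup_{z\to\infty}z^{-\gamma}\log W_z(\mathcal E),\qquad \underline w(\mathcal E)=\liminf_{z\to\infty}z^{-\gamma}\log W_z(\mathcal E).$$

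For a compact set $S$ and a compact convex set $B$, possibly empty, let
$$\mathcal E(S,B)=\big\{X\subset S\text{ finite}:\ \xi\notin[B\cup(X\setminus\{\xi\})]\text{ for all }\xi\in X\big\}.$$
This family contains $\emptyset$ and is closed under taking subsets. It increases with $S$ and decreases with $B$. Splitting $X$ into $X\cap S$ and $X\setminus S$ gives
$$\overline w(\mathcal E(S\cup S',B))\le\overline w(\mathcal E(S,B))+\overline w(\mathcal E(S',B)). \tag{2}$$

**Lemma 7.** For every convex body $S$, we have $\overline w(\mathcal E(S,\emptyset))\le c|S|^\gamma$.

*Proof.* In the continuous case, enclose $S$ in a parallelepiped of volume at most $c|S|$. Since $1/\gamma=1+2/(d-1)$, (D) gives
$$W_z(\mathcal E(S,\emptyset))\le\sum_n\frac{(cz|S|)^n}{n!^{1/\gamma}}\le\Big(\sum_n\frac{(cz|S|)^{\gamma n}}{n!}\Big)^{1/\gamma}=e^{(cz|S|)^\gamma/\gamma}.$$

In the lattice case, (D) allows at most $\exp(c(z|S|)^\gamma)$ classes of full-dimensional polytopes. A polytope in a given class is determined by the images of $d+1$ affinely independent vertices of a representative. This leaves polynomially many choices in $z$. A lower-dimensional set in convex position can be extended to a full-dimensional one by adding at most $d+1$ lattice points of $S$. This costs another polynomial factor. ∎

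### The model cap

Let $P_s=\{y\ge|x|^2+s\}$ and $P=P_0$. For small $\varepsilon>0$ put
$$S_\varepsilon=P_{-\varepsilon}\cap\{y\le1+\varepsilon\},\qquad B_\varepsilon=P_\varepsilon\cap\{y\le2-\varepsilon\},\qquad \mathcal E_\varepsilon=\mathcal E(S_\varepsilon,B_\varepsilon).$$
The part of $\partial P$ above $\mathbb B$ has affine area $\omega=2^\gamma|\mathbb B|$. Define
$$\alpha(\varepsilon)=\overline w(\mathcal E_\varepsilon),\qquad \alpha=\inf_{\varepsilon>0}\alpha(\varepsilon)=\lim_{\varepsilon\to0}\alpha(\varepsilon),\qquad \sigma=\alpha/\omega .$$
By Lemma 7, $0\le\sigma<\infty$. Each of the two cases has its own constant $\sigma$.

**Lemma 8.** For each small $\varepsilon$ there is an open neighbourhood $\mathcal O_\varepsilon$ of $\mathbb Z^d$ in $\mathcal L$ and a number $z_0(\varepsilon)$ such that
$$W_z(\mathcal E_{\varepsilon/2})\le W_M(\mathcal E_\varepsilon)\le W_z(\mathcal E_{2\varepsilon})$$
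for every medium $M$ of intensity $z\ge z_0(\varepsilon)$ with shape in $\mathcal O_\varepsilon$.

*Proof.* We can write $M=gM_z$, where the linear part of $g$ is close to the identity and its translation part is $O(z^{-1/d})$. For $\varepsilon'<\varepsilon$ we have $S_{\varepsilon'}\subset\operatorname{int}S_\varepsilon$ and $B_\varepsilon\subset\operatorname{int}B_{\varepsilon'}$. Hence $g\mathcal E_{\varepsilon/2}\subset\mathcal E_\varepsilon\subset g\mathcal E_{2\varepsilon}$ when $g$ is close enough to the identity. ∎

### Charts

Let $C$ be a convex body. A fine polyhedral fan with apex inside $C$ cuts $\partial C$ into finitely many compact pieces. They have disjoint relative interiors and null relative boundaries. In suitably rotated coordinates, each piece is the graph over a compact set $A$ of a Lipschitz convex function $f:\mathbb R^m\to\mathbb R$. Near the piece, $C$ coincides with the epigraph of $f$. Put $\varphi=(\det D^2f)^{1/(d+1)}$.

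Suppose that $f$ has a second-order expansion at $p$ and that $\varphi(p)>0$. Set $L=(\frac12D^2f(p))^{-1/2}$ and
$$E_{p,r}=p+rL\mathbb B,\qquad g_{p,r}(x,y)=\big(p+rLx,\ f(p)+r\langle\nabla f(p),Lx\rangle+r^2y\big).$$
The map $g_{p,r}^{-1}$ sends the graph of $f$ to the graph of a function that converges locally uniformly to $|x|^2$ as $r\to0$. Since $\det g_{p,r}=r^{d+1}\det L$ and $\varphi(p)=2^\gamma(\det L)^{\gamma-1}$,
$$\omega\,(\det g_{p,r})^\gamma=\varphi(p)\,|E_{p,r}|. \tag{3}$$

## 4. The upper bound

For a set $\mathcal U$ of compact convex sets, let $\mathcal V(\mathcal U)$ be the family of vertex sets of the polytopes in $\mathcal U$.

**Proposition 9.** For every $C\in\mathcal C(K)$ and $\eta>0$, some neighbourhood $\mathcal U$ of $C$ satisfies
$$\overline w(\mathcal V(\mathcal U))\le\sigma\Omega(C)+\eta .$$

*Proof.* If $|C|=0$, apply Lemma 7 to a thin neighbourhood of $C$. So let $C$ be a convex body. For compact $\Gamma\subset\partial C$, define
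$$F(\Gamma)=\inf\overline w(\mathcal E(S,B)),$$
where $S$ ranges over compact neighbourhoods of $\Gamma$ in $\mathbb R^d$, and $B$ over convex bodies in $\operatorname{int}C$. The function $F$ is monotone. It is finitely subadditive by (2), because two choices of $B$ can be replaced by their convex hull. By Lemma 7,
$$F(\Gamma)\le c\,|[\Gamma]|^\gamma. \tag{4}$$

It suffices to prove $F(\partial C)\le\sigma\Omega(C)$. Indeed, take $S$ and $B$ almost attaining $F(\partial C)$, and enlarge $B$ so that $S\cup B$ is a neighbourhood of $C$. Every polytope close enough to $C$ lies in $S\cup B$ and contains $B$ in its interior. Its vertex set therefore belongs to $\mathcal E(S,B)$.

We work in one chart $(A,f)$, and write $F(E)$ for the value of $F$ on the graph over $E$. By subadditivity, it is enough to prove
$$F(A)\le\sigma\int_A\varphi. \tag{5}$$

*Step 1: small sets contribute little.* We claim that there is a constant $c_f$, depending on the chart, such that
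$$F(E)\le c_f|E|^{1-\gamma}\qquad\text{for all compact }E\subset A. \tag{6}$$

Take a grid of cubes of side $r$. The cube with centre $q$ lies in the convex hull of the points $q\pm mre_j$, $j\le m$. If $\ell$ is an affine function supporting $f$ at $q$, then on this cube
$$0\le f-\ell\le\Delta_q:=\sum_{j=1}^m\big(f(q+mre_j)+f(q-mre_j)-2f(q)\big).$$
So the graph over the cube has a convex hull of volume at most $r^m\Delta_q$.

Sum over the centres $q$ in a fixed box containing a neighbourhood of $A$. Along each grid line in direction $e_j$, the $j$th term telescopes to $O(r)$, because $f$ is Lipschitz. There are $O(r^{1-m})$ lines, so $\sum_qr^m\Delta_q=O(r^2)$.

Let $N_r$ be the number of cubes meeting $E$. By (4), Hölder's inequality and the identity $2\gamma=m(1-\gamma)$,
$$F(E)\le cN_r^{1-\gamma}\Big(\sum_qr^m\Delta_q\Big)^\gamma\le c_f(N_rr^m)^{1-\gamma}.$$
Since $E$ is compact, $N_rr^m\to|E|$ as $r\to0$. This proves (6).

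*Step 2: the bound at a typical point.* Fix $\theta>0$. We claim that for almost every $p\in A$ there is an origin-symmetric convex body $E$ such that
$$F(p+rE)\le(\sigma\varphi(p)+\theta)\,|rE| \tag{7}$$
along a sequence $r\to0$. By (B), we may assume that $f$ has a second-order expansion at $p$.

Suppose that $\varphi(p)=0$. For any $\tau>0$ there is a centred box $E$ of volume $1$ on which $\langle D^2f(p)x,x\rangle\le\tau$: take it long in a null direction and thin in the others. For small $r$, the graph over $p+rE$ has a convex hull of volume at most $\tau r^{m+2}$. By (4), $F(p+rE)\le c\tau^\gamma r^m$. This gives (7) for small $\tau$.

Suppose that $\varphi(p)>0$, and fix $\varepsilon$. For small $r$, the set $g_{p,r}S_\varepsilon$ is a neighbourhood of the graph over $E_{p,r}$, and $g_{p,r}B_\varepsilon\subset\operatorname{int}C$. Hence
$$F(E_{p,r})\le\overline w(g_{p,r}\mathcal E_\varepsilon).$$

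In the coordinates of the chart, $M_z$ has a fixed shape $\Lambda$. The medium $g_{p,r}^{-1}M_z$ then has shape
$$\widehat L\,a_r\,u_{\nabla f(p)}\Lambda,$$
where $\widehat L$ is $\operatorname{diag}(L^{-1},1)$ rescaled to determinant $1$. By (B), for almost every $p$ with $\varphi(p)>0$, the slope $\nabla f(p)$ avoids the null set of Lemma 6(b). For such $p$, the shape lies in $\mathcal O_\varepsilon$ along a sequence $r\to0$. For these $r$, Lemma 8 and (3) give
$$F(E_{p,r})\le\alpha(2\varepsilon)(\det g_{p,r})^\gamma=\frac{\alpha(2\varepsilon)}{\omega}\,\varphi(p)\,|E_{p,r}|.$$
This gives (7) for small $\varepsilon$.

*Step 3: covering.* Let $O$ be a small open neighbourhood of $A$. By Step 2 and (C), there are finitely many disjoint convex bodies $E_i\subset O$ such that
$$F(E_i)\le\int_{E_i}(\sigma\varphi+2\theta),\qquad \Big|A\setminus\bigcup\operatorname{int}E_i\Big|<\theta .$$
The uncovered set is compact, so (6) yields
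$$F(A)\le\int_O(\sigma\varphi+2\theta)+c_f\theta^{1-\gamma}.$$
Let $\theta\to0$ and shrink $O$ to $A$. This proves (5). ∎

## 5. Gluing, and the lower bound for the paraboloid

Let $C$ be a closed convex set. A *cap* of $C$ is its intersection with a closed half-space. For $D\subset C$, call a finite set $X\subset D$ *exposed in $D$* if each $\xi\in X$ lies in a closed half-space that misses both $X\setminus\{\xi\}$ and $C\setminus D$. Three facts are immediate from the definition.

* A single point of a cap is exposed in that cap.
* If the sets $D_i$ are disjoint and $X_i$ is exposed in $D_i$, then $\bigcup X_i$ is exposed in $\bigcup D_i$.
* An exposed set is in convex position.

Fix $\delta\in(0,\frac12)$. Call $\varepsilon$ *$\delta$-small* if $3\varepsilon<\delta$ and $B_\varepsilon$ contains the midpoint of every pair
$$\xi\in S_\varepsilon,\qquad\xi'\in P_{-3\varepsilon}\cap\{y=1+\delta\}.$$
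For $\varepsilon=0$ these midpoints form a compact subset of the interior of $P\cap\{y\le2\}$, because $P$ is strictly convex. So all sufficiently small $\varepsilon$ are $\delta$-small.

Given such $\delta$ and $\varepsilon$, say that an affine bijection $g$ *fits* $C$ if
$$S_\varepsilon\subset (g^{-1}C)\cap\{y\le1+\delta\}\subset P_{-3\varepsilon}.$$
Its cap is $D(g)=C\cap g\{y\le1+\delta\}$.

**Lemma 10.** If $g$ fits $C$, then every $X\in g\mathcal E_\varepsilon$ is exposed in $D(g)$.

*Proof.* We may assume that $g$ is the identity. Let $\xi\in X$. Some closed half-space $H$ contains $\xi$ and misses $B_\varepsilon\cup(X\setminus\{\xi\})$. Suppose that $H$ contains a point of $C$ with $y>1+\delta$. By convexity, $H\cap C$ contains a point $\xi'$ with $y=1+\delta$. The midpoint of $\xi$ and $\xi'$ then lies in $H\cap B_\varepsilon$, a contradiction. ∎

The constant $\alpha$ was defined through a subsequence of intensities and one particular lattice. The next proposition removes both restrictions.

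**Proposition 11.** For every affine bijection $g$ and every small $\varepsilon_0>0$,
$$\underline w(g\mathcal E_{\varepsilon_0})\ge\alpha\,|\det g|^\gamma .$$

*Proof.* By covariance, it suffices to show that
$$\liminf z^{-\gamma}\log W_M(\mathcal E_{\varepsilon_0})\ge\alpha$$
for media $M$ of intensity $z\to\infty$ and of a fixed shape $\Lambda$. We may assume $\alpha>0$. Fix $\delta<\min(\alpha,\frac12)$ and a $\delta$-small $\varepsilon$. Choose $z_0(\varepsilon)\le z_1<z_2<\dots\to\infty$ with
$$\log W_{z_j}(\mathcal E_{\varepsilon/2})\ge(\alpha-\delta)z_j^\gamma .$$
Put $\rho_j=z_j^{1/(d+1)}$, $s=z^{-1/(d+1)}$ and $r_j=s\rho_j$.

*Step 1: good balls.* Consider the maps
$$T_{p,r}(x,y)=\big(p+rx,\ |p|^2+2r\langle p,x\rangle+r^2(y+\varepsilon)\big).$$
We have $T_{p,r}^{-1}P=P_{-\varepsilon}$, so $T_{p,r}$ fits $P$. Its cap is the convex hull of the part of $\partial P$ above the ball with centre $p$ and radius $r\sqrt{1+\delta+\varepsilon}\le(1+\delta)r$. On this cap, $y-|x|^2\le2r^2$.

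The medium $T_{p,r_j}^{-1}M$ has intensity $z_j$ and shape $a_{r_j}u_{2p}\Lambda$. If this shape lies in $\mathcal O_\varepsilon$, call $p+(1+\delta)r_j\mathbb B$ a *good ball of index $j$*. For a good ball, Lemma 8 gives
$$\log W_M(T_{p,r_j}\mathcal E_\varepsilon)\ge(\alpha-\delta)z_j^\gamma=(\alpha-\delta)z^\gamma r_j^m. \tag{8}$$

*Step 2: packing.* We claim that for all large $z$, finitely many disjoint good balls inside $\mathbb B$ cover a proportion at least $1-\delta$ of it, with indices bounded independently of $z$.

Fix $\eta\in(0,1)$ and an integer $N$. Apply Lemma 6(a) to successive tails of the sequence $(\rho_j)$. This gives finite index sets $J_1,\dots,J_N$ with two properties.

* If $i\in J_k$, $j\in J_l$ and $k<l$, then $\rho_i\le\eta\rho_j$.
* For large $z$ and each $k$, all points of $\mathbb B$ outside a set of measure at most $\eta$ are centres of good balls with index in $J_k$.

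Take $z$ so large that all these balls have radius less than $\eta$. We select balls in $N$ rounds, using $J_N,J_{N-1},\dots,J_1$ in turn.

Suppose that the earlier rounds leave measure $v$ of $\mathbb B$ uncovered. Consider the good balls of the current round whose centres lie in $(1-\eta)\mathbb B$ and outside the concentric $(1+\eta)$-dilates of all earlier balls. They lie in $\mathbb B$ and miss all earlier balls. The earlier balls are disjoint, so dilating them adds measure at most $c\eta$. The available centres therefore have measure at least $v-c'\eta$.

By the elementary covering lemma for balls, we can select finitely many disjoint available balls of total measure at least $5^{-m}(v-c'\eta)$. After $N$ rounds, the uncovered measure is at most
$$c'\eta+(1-5^{-m})^N|\mathbb B|.$$
Choosing $\eta$ small and $N$ large proves the claim.

*Step 3: gluing.* The caps of the selected balls are disjoint and lie in $P\cap\{y\le1\}\subset S_{\varepsilon_0}$. For large $z$ they miss $B_{\varepsilon_0}$, since their radii tend to $0$. Choose one member of $T_{p,r_j}\mathcal E_\varepsilon$ for each selected ball. By Lemma 10, the union belongs to $\mathcal E_{\varepsilon_0}$. The product rule, (8) and Step 2 give
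$$z^{-\gamma}\log W_M(\mathcal E_{\varepsilon_0})\ge(\alpha-\delta)\frac{1-\delta}{(1+\delta)^m}$$
for all large $z$. Let $\delta\to0$. ∎

## 6. The lower bound for convex bodies

In the continuous case, write $W_z(\mathcal E)=\sum_nZ_n(\mathcal E)z^n$.

**Proposition 12.** Let $\mathcal U$ be open in $\mathcal C(K)$, and let $C\in\mathcal U$. In the lattice case,
$$\underline w(\mathcal V(\mathcal U))\ge\sigma\Omega(C).$$
In the continuous case,
$$\liminf_{n\to\infty}n^{1/\gamma}Z_n(\mathcal V(\mathcal U))^{1/n}\ge\big(e\gamma\sigma\Omega(C)\big)^{1/\gamma}.$$

*Proof.* Convex bodies are dense in $\mathcal C(K)$. By this and Lemma 5, we may assume that $C$ is a smooth body.

Choose disjoint small caps $G_0,G_1,\dots,G_q$ of $C$, with nonempty interiors, such that every compact convex subset of $C$ meeting each of $G_1,\dots,G_q$ belongs to $\mathcal U$. Let $\Omega'$ be the affine area of $\Gamma=\partial C\setminus\bigcup G_i$. By taking the caps small, we can make $\Omega'$ as close to $\Omega(C)$ as we wish. Put $\beta=\sigma\Omega'$. It suffices to prove both bounds with $\beta$ in place of $\sigma\Omega(C)$.

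*Step 1: covering $\Gamma$ with model caps.* For each $\theta>0$ we construct a family $\mathcal G$ of sets exposed in $C\setminus\bigcup G_i$ such that
$$\underline w(\mathcal G)\ge\beta-\theta,\qquad\text{and in the continuous case also}\quad\overline w(\mathcal G)\le\beta+\theta. \tag{9}$$

Fix $\delta$ and a $\delta$-small $\varepsilon$. Take a point of $\Gamma$ interior to a chart, lying above $p$, and put $g(x,y)=g_{p,r}(x,y+2\varepsilon)$. As $r\to0$, the convex set $(g^{-1}C)\cap\{y\le1+\delta\}$ converges to $P_{-2\varepsilon}\cap\{y\le1+\delta\}$. So for small $r$, the map $g$ fits $C$, and $D(g)$ misses every $G_i$. Also, $D(g)\cap\partial C$ lies in the graph over $E_{p,(1+\delta)r}$, since $1+\delta+3\varepsilon\le(1+\delta)^2$.

Apply (C) to the ellipsoids $E_{p,(1+\delta)r}$ inside each chart, and use (3) and the continuity of $\varphi$. We obtain finitely many fitting maps $g_i$ such that the sets $D(g_i)\cap\partial C$ are disjoint and
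$$\omega\sum_i|\det g_i|^\gamma=\Omega'+O(\delta).$$
The caps $D(g_i)$ are then disjoint too. Indeed, a nonempty intersection of two half-spaces is connected and unbounded, so if it meets $C$ it meets $\partial C$.

Let $\mathcal G$ consist of the unions $\bigcup X_i$ with $X_i\in g_i\mathcal E_\varepsilon$. These are exposed by Lemma 10. The product rule and Proposition 11 give
$$\underline w(\mathcal G)\ge\alpha\sum_i|\det g_i|^\gamma .$$
In the continuous case, covariance also gives $\overline w(\mathcal G)\le\alpha(\varepsilon)\sum_i|\det g_i|^\gamma$. For small $\delta$ and $\varepsilon$, this proves (9).

*Step 2: the lattice case.* For large $z$, each of $G_1,\dots,G_q$ contains a lattice point. Adding one such point from each cap maps the lattice members of $\mathcal G$ injectively into $\mathcal V(\mathcal U)$. Let $\theta\to0$.

*Step 3: the continuous case.* Here we must obtain exactly $n$ points. We may assume $\beta>0$. Since $C$ is a smooth body, there is $c_0>0$ such that, for every $j\ge1$, the cap $G_0$ contains $j$ disjoint caps of $C$, each of volume at least $c_0j^{-1/\gamma}$. To see this, take caps with diameter of order $j^{-1/m}$ and depth of order $j^{-2/m}$.

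Fix $\tau\in(0,1)$ so small that $c_0(3\tau\gamma\beta)^{-1/\gamma}\ge1$. Since $s(1-\log s)<1$ for $s\ne1$, all small $\theta$ satisfy
$$(\beta+\theta)s-\beta s\log s<\beta-\theta\qquad\text{for }s=1\pm\tau. \tag{10}$$
Take $\mathcal G$ from Step 1 for such a $\theta$. Given $n$, define $\nu$ and $z$ by
$$\nu=\frac n{1+2\tau}=\gamma\beta z^\gamma .$$

Consider the two tails $k\ge(1+\tau)\nu$ and $k\le(1-\tau)\nu$ of the series $\sum_kZ_k(\mathcal G)z^k$. With $s=1+\tau$ and $s=1-\tau$ respectively, each is at most
$$s^{-s\nu/\gamma}\,W_{s^{1/\gamma}z}(\mathcal G)\le\exp\Big(z^\gamma\big((\beta+\theta)s-\beta s\log s+o(1)\big)\Big).$$
By (9) and (10), both tails are $o(W_z(\mathcal G))$. Hence for large $n$ there is $k$ with
$$|k-\nu|\le\tau\nu,\qquad Z_k(\mathcal G)z^k\ge e^{(\beta-2\theta)z^\gamma}.$$

Put $j=n-k-q$, so that $1\le j\le3\tau\nu$ for large $n$. To a $k$-point member of $\mathcal G$, add one point in each of $G_1,\dots,G_q$, and one point in each of the $j$ small caps in $G_0$. The result is an $n$-point member of $\mathcal V(\mathcal U)$. By the product rule and the choice of $\tau$,
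$$Z_n(\mathcal V(\mathcal U))z^n\ge Z_k(\mathcal G)z^k\cdot\big(c_0zj^{-1/\gamma}\big)^j\prod_{i=1}^q\big(z|G_i|\big)\ge e^{(\beta-2\theta)z^\gamma}.$$
Therefore, for large $n$,
$$n^{1/\gamma}Z_n(\mathcal V(\mathcal U))^{1/n}\ge\big((1+2\tau)\gamma\beta\big)^{1/\gamma}\exp\Big(\frac{\beta-2\theta}{(1+2\tau)\gamma\beta}\Big).$$
Let $\theta\to0$, and then $\tau\to0$. ∎

## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Take the lattice case with $z=t^d$. For $\mathcal U\subset\mathcal C(K)$, the weight $W_z(\mathcal V(\mathcal U))$ is the number of members of $\mathcal P_t(K)$ in $\mathcal U$. Proposition 12 gives
$$\underline w(\mathcal V(\mathcal U))\ge\sigma\sup_{\mathcal U}\Omega\qquad\text{for open }\mathcal U.$$
A closed set is covered by finitely many of the neighbourhoods from Proposition 9. Hence
$$\overline w(\mathcal V(\mathcal F))\le\sigma\sup_{\mathcal F}\Omega\qquad\text{for closed }\mathcal F.$$
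Taking $\mathcal U=\mathcal F=\mathcal C(K)$ gives the limit, with $b_d=\sigma$. Dividing by the total count gives the large deviation principle.

Finally, let $K$ be the unit ball. By (D), some member of $\mathcal P_t(K)$ has at least $ct^{d\gamma}$ vertices. Its nonempty sets of vertices span distinct members of $\mathcal P_t(K)$. So $b_d>0$. ∎

**Proof of Theorem 1.** Take the continuous case. Let $\pi_n(\mathcal U)$ be the probability that the hull of $n+k_n$ points has exactly $n$ vertices and belongs to $\mathcal U$. Choosing which points are the vertices gives
$$\pi_n(\mathcal U)=\binom{n+k_n}{n}\int_{K^n}\mathbf 1\big\{\{\xi_1,\dots,\xi_n\}\in\mathcal V(\mathcal U)\big\}\,\big|[\xi_1,\dots,\xi_n]\big|^{k_n}\,d\xi. \tag{11}$$
Without the volume factor, the integral equals $n!\,Z_n(\mathcal V(\mathcal U))$.

Let $\mathcal U$ be a neighbourhood of $C$ from Proposition 9, and put $\beta=\sigma\Omega(C)+\eta$. Apply the inequality $Z_n\le z^{-n}W_z$ with $z^\gamma=n/(\gamma\beta)$. This gives
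$$\limsup_n n^{1/\gamma}Z_n(\mathcal V(\mathcal U))^{1/n}\le(e\gamma\beta)^{1/\gamma}.$$
Proposition 12 is the matching lower bound. Volume is continuous on $\mathcal C(K)$, and
$$n!^{1/n}\sim\frac ne,\qquad\binom{n+k_n}{n}^{1/n}\to A_\lambda:=\frac{(1+\lambda)^{1+\lambda}}{\lambda^\lambda},\qquad\frac1\gamma-1=\frac2{d-1}.$$

Set $c_d=e^{-1}(e\gamma\sigma)^{1/\gamma}$. Apply (11) on small neighbourhoods, and use finite covers as before. For open $\mathcal U$ and closed $\mathcal F$ we obtain
$$\liminf_n n^{2/(d-1)}\pi_n(\mathcal U)^{1/n}\ge c_dA_\lambda\sup_{\mathcal U}\Phi_\lambda,$$
$$\limsup_n n^{2/(d-1)}\pi_n(\mathcal F)^{1/n}\le c_dA_\lambda\sup_{\mathcal F}\Phi_\lambda .$$
Taking the whole space gives the limit. The lower bound for the cube in (D) shows that $c_d>0$. Dividing by $Q_{n,k_n}(K)$ then gives the large deviation principle. Comparison with Bárány's theorem [3] at $\lambda=0$ gives $c_2=e^2/4$. ∎

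## 8. Uniqueness of the maximizer

Maximizers of $\Phi_\lambda$ exist by upper semicontinuity and compactness. They have nonempty interior, since the maximum is positive.

**Lemma 13.** If $C$ maximizes $\Phi_\lambda$ in $\mathcal C(K)$ and $C+v\subset K$, then $v=0$.

*Proof.* Suppose $v\ne0$. Choose an affine function $\ell$ that increases strictly in direction $v$ and satisfies $0\le\ell\le1$ on $C$. The affine map $g(\xi)=\xi+\ell(\xi)v$ sends $C$ into $K$ and has determinant greater than $1$. So $\Phi_\lambda(gC)>\Phi_\lambda(C)$, a contradiction. ∎

It is therefore enough to show that any two maximizers are translates.

Let $C_0,C_1\subset\mathbb R^3$ be convex bodies, and let $e$ be a unit vector. Let $\ell_i$ be the width of $C_i$ in direction $e$. The *relative height* of a point $\xi\in C_i$ is
$$s_i(\xi)=\frac{\langle\xi,e\rangle+h_{C_i}(-e)}{\ell_i}\in[0,1].$$
We add slices of equal relative height:
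$$C_0+_eC_1=\{\xi_0+\xi_1:\ \xi_i\in C_i,\ s_0(\xi_0)=s_1(\xi_1)\}.$$
This is a linear image of a compact convex set, so it is compact and convex. It is contained in $C_0+C_1$.

**Lemma 14.** There is a compact convex set $C_e\subset C_0+_eC_1$ such that
$$\frac{\Omega(C_e)}{\sqrt{\ell_0+\ell_1}}\ge\frac{\Omega(C_0)}{\sqrt{\ell_0}}+\frac{\Omega(C_1)}{\sqrt{\ell_1}}. \tag{12}$$

*Proof.* Take $e$ vertical, and consider first one smooth body $C$ of vertical width $\ell$. Let $h(\vartheta,y)$ be the support function of its slice at height $y$, in the direction $\mathbf n=(\cos\vartheta,\sin\vartheta)$. Then $R:=h+h_{\vartheta\vartheta}>0$, and $h$ is concave in $y$. With $\mathbf n'=d\mathbf n/d\vartheta$, the boundary of $C$, apart from its top and bottom points, is parametrized by
$$X(\vartheta,y)=(h\mathbf n+h_\vartheta\mathbf n',\ y).$$

Direct calculation gives $N:=X_\vartheta\times X_y=R\,(\mathbf n,-h_y)$ and
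$$\langle X_{\vartheta\vartheta},N\rangle=-R^2,\qquad\langle X_{\vartheta y},N\rangle=0,\qquad\langle X_{yy},N\rangle=Rh_{yy}.$$
Thus $\kappa=R^3(-h_{yy})/|N|^4$, while the area element is $|N|\,d\vartheta\,dy$. The affine area element is therefore $R^{3/4}(-h_{yy})^{1/4}\,d\vartheta\,dy$. In terms of the relative height $s$,
$$\frac{\Omega(C)}{\sqrt\ell}=\int_0^1\!\!\int_0^{2\pi}(h+h_{\vartheta\vartheta})^{3/4}(-h_{ss})^{1/4}\,d\vartheta\,ds. \tag{13}$$

If $C_0$ and $C_1$ are smooth bodies, take $C_e=C_0+_eC_1$. Its width is $\ell_0+\ell_1$, and its function $h(\vartheta,s)$ is the sum of those of $C_0$ and $C_1$. So the same parametrization and formula (13) apply to it. The function $(a,b)\mapsto a^{3/4}b^{1/4}$ is concave and homogeneous of degree one, hence superadditive. This gives (12).

In general, approximate $C_0$ and $C_1$ by Lemma 5, and let $C_e$ be a subsequential limit of the corresponding sums. The relative height functions converge, so $C_e\subset C_0+_eC_1$. Upper semicontinuity preserves (12). ∎

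**Proof of Theorem 3.**

*Case 1.* Let $C_0$ and $C_1$ be maximizers, with common affine surface area $\Omega^*$. Fix $e$, and take $C_e$ from Lemma 14. Then
$$\tfrac12C_e\subset\tfrac12(C_0+C_1)\subset K .$$
In $\mathbb R^3$, the functional $\Omega$ is homogeneous of degree $3/2$. So (12) gives
$$\Omega^*\ge\Omega(\tfrac12C_e)\ge\Omega^*\Big(\frac{\ell_0+\ell_1}2\Big)^{1/2}\,\frac{\ell_0^{-1/2}+\ell_1^{-1/2}}2\ge\Omega^* .$$
The last inequality is strict unless $\ell_0=\ell_1$, by strict convexity of $\ell\mapsto\ell^{-1/2}$. Since $C_0$, $C_1$ and $e$ were arbitrary, we have shown two things:

* any two maximizers have the same width in every direction;
* $\frac12C_e$ is itself a maximizer.

Hence $\frac12C_e$ has the same width in every direction as $\frac12(C_0+C_1)$, which contains it. The two sets are therefore equal. It follows that
$$C_0+_eC_1=C_0+C_1\qquad\text{for every }e. \tag{14}$$

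Fix an extreme point $\xi$ of $C_0+C_1$. Its decomposition $\xi=\xi_0+\xi_1$ with $\xi_i\in C_i$ is unique. Indeed, a different decomposition $\xi_0'+\xi_1'$ would make $\xi$ the midpoint of the distinct points $\xi_0+\xi_1'$ and $\xi_0'+\xi_1$.

By (14), $s_0(\xi_0)=s_1(\xi_1)$ for every $e$. Since $\ell_0=\ell_1$, this says
$$h_{C_0-\xi_0}(-e)=h_{C_1-\xi_1}(-e)\qquad\text{for every }e.$$
So $C_0$ and $C_1$ are translates. By Lemma 13, they are equal.

*Case 2.* For $\lambda=0$ this is Bárány's theorem [2]. Let $\lambda>0$, let $C_0$ and $C_1$ be maximizers, and put $C=\frac12(C_0+C_1)\subset K$. In the plane, (1) reads $\Omega=\int_0^{2\pi}(h+h'')^{2/3}$, which is concave in $h$. Hence
$$\Omega(C)\ge\sqrt{\Omega(C_0)\Omega(C_1)} .$$
The Brunn–Minkowski inequality gives $|C|\ge\sqrt{|C_0||C_1|}$, with equality only for translates. Maximality forces equality, and Lemma 13 gives $C_0=C_1$.

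*Case 3.* If $K$ is an ellipsoid, (A) gives
$$\Phi_\lambda(C)\le\big(|C|/|K|\big)^{1+\lambda}\,\Phi_\lambda(K).$$
The right side is less than $\Phi_\lambda(K)$ for every $C\in\mathcal C(K)$ other than $K$. ∎
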